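\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SHI}{\mathit{SHI}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Bl}{\mathrm{Bl}_5\mathbb{CP}^2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On entropy and intersection numbers in $SU(2)$ character varieties for punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mapping class group of a punctured surface acts symplectically on the space of irreducible traceless $SU(2)$ characters. Daemi and Scaduto proved that the action is faithful up to symplectic isotopy when the number of punctures is odd and the space has dimension greater than $2$. A quantitative form of their theorem is proved here: any symplectomorphism isotopic to the action of a mapping class has topological entropy at least that of the mapping class. The parity hypothesis is also removed, and faithfulness is decided for every punctured surface of negative Euler characteristic. Also computed is the minimal intersection number of any two Lagrangian spheres in the monotone $5$-point blowup of the projective plane. The main technical result bounds the sutured instanton homology of a Heegaard diagram with one pair of curves from below by their geometric intersection number.
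\end{abstract}

\tableofcontents

\section{Introduction}

Fix a closed oriented surface $\Sigma_{g,n}$ of genus $g$ with $n\geq 1$ marked points, and let $F$ be the complement of small open disks around these points. Write $M_{g,n}$ for the space of conjugacy classes of irreducible representations $\pi_1(F)\to SU(2)$ which are traceless on each boundary circle. This is a symplectic manifold of dimension $6g+2n-6$ \cite{GHJW}. For odd $n$, irreducibility is automatic and $M_{g,n}$ is closed. The group $\Gamma_{g,n}=\Mod(\Sigma_{g,n})\ltimes H^1(F;\Z/2)$ acts on $M_{g,n}$, the second factor by changing signs of holonomies. We obtain a homomorphism
\[
\rho_{g,n}:\Gamma_{g,n}\to \pi_0\Symp(M_{g,n}).
\]
Symplectomorphisms and isotopies are smooth, with no condition on supports.

Daemi and Scaduto showed that $\rho_{g,n}$ is injective when $n$ is odd and $3g+n>4$ \cite[Theorem 1.1]{DS}. Their proof rests on deciding when certain instanton homology groups vanish. In this paper we bound the ranks of such groups from below by intersection numbers of curves. This strengthens their theorem in two directions, and answers a question of theirs about Lagrangian spheres.

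\subsubsection*{Entropy in the symplectic mapping class group of $M_{g,n}$}

For $\phi\in\Mod(\Sigma_{g,n})$, let $h(\phi)$ be the topological entropy of its Nielsen--Thurston representative. It is positive exactly when $\phi$ has a pseudo-Anosov component, and it is the logarithm of the dilatation when $\phi$ is pseudo-Anosov.

\begin{theorem}\label{thm:entropy}
Let $n$ be odd and $3g+n>4$, and let $\xi\in\Gamma_{g,n}$ lie over $\phi\in\Mod(\Sigma_{g,n})$. Then every symplectomorphism $f$ in the class $\rho_{g,n}(\xi)$ satisfies
\[
\htop(f)\geq h(\phi).
\]
\end{theorem}

\noindent For these surfaces, every non-trivial normal subgroup of $\Mod(\Sigma_{g,n})$ has an element with $h>0$. Thus the single case $f=\mathrm{id}$ of Theorem \ref{thm:entropy} gives the injectivity of $\rho_{g,n}$ on the mapping class group. The bound does not come from smooth topology: pure mapping classes act on $M_{0,5}$ by products of squared Dehn twists, and these are smoothly isotopic to the identity \cite{Seidel}. Together with an elementary upper bound, the theorem gives:

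\begin{corollary}\label{cor:zero}
Under the same hypotheses, $\rho_{g,n}(\xi)$ contains a symplectomorphism of zero entropy if and only if $\phi$ has no pseudo-Anosov component.
\end{corollary}

The closest earlier result is due to Smith \cite[Theorem 1.4]{Smith}. He showed that a hyperelliptic mapping class acts on an intersection of two quadrics with positive Floer-theoretic entropy exactly when it has a pseudo-Anosov component. In genus $2$ that manifold is the odd character variety of a closed surface. Entropy of products of Dehn twists in plumbings is studied in \cite{GWX1,GWX2,KK}. For the algebraic action on character varieties, as opposed to its whole isotopy class, see Fried \cite{Fried} and Cantat \cite{Cantat} for the one-holed torus and four-holed sphere, and Hadari \cite{Hadari} for algebraic entropy.

\subsubsection*{Surfaces with an even number of punctures}

When $n$ is even there are reducible characters, and their removal leaves $M_{g,n}$ non-compact. Our method still applies.

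\begin{theorem}\label{thm:faithful}
Let $n\geq 1$ be of either parity, with $2g+n\geq 3$. The homomorphism
\[
\Mod(\Sigma_{g,n})\to\pi_0\Symp(M_{g,n})
\]
is injective if and only if $2g+n\geq 5$. In that case $\ker\rho_{g,n}\subset H^1(F;\Z/2)$.
\end{theorem}

\noindent For odd $n$ the conditions $2g+n\geq5$ and $3g+n>4$ agree, and it is shown in \cite{DS} that the finite group $H^1(F;\Z/2)$ also injects. We do not decide whether this finite group injects for even $n$.

\subsubsection*{Intersections of Lagrangian spheres in $\Bl$}

The space $M_{0,5}$ is the monotone del Pezzo surface $\Bl$. An essential non-peripheral simple closed curve $\gamma\subset\Sigma_{0,5}$ and a sign $\epsilon$ determine a Lagrangian sphere $\Lambda^\epsilon_\gamma$, consisting of the characters with holonomy $\epsilon\cdot\mathrm{id}$ along $\gamma$. By \cite[Theorem 1.2]{DS}, each Hamiltonian isotopy class of Lagrangian spheres contains exactly one of these. Let $\mathfrak n(\Lambda,\Lambda')$ be the least number of intersection points of transverse Hamiltonian images of $\Lambda$ and $\Lambda'$, and let $i(\cdot,\cdot)$ denote geometric intersection number.

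\begin{theorem}\label{thm:delpezzo}
For any two non-isotopic signed curves $(\gamma,\epsilon)$ and $(\gamma',\epsilon')$ in $\Sigma_{0,5}$,
\[
\mathfrak n(\Lambda_\gamma^\epsilon,\Lambda_{\gamma'}^{\epsilon'})=\tfrac12\, i(\gamma,\gamma').
\]
\end{theorem}

\noindent Daemi and Scaduto asked whether the two sides are related in general. They proved the formula when $\gamma$ and $\gamma'$ do not fill the surface \cite[Theorem 1.5]{DS}. The corresponding formula for matching spheres in Milnor fibers of type $A$ is due to Khovanov and Seidel \cite{KS}, and our upper bound adapts their construction.

\subsubsection*{Lagrangians from curves and sutured instanton homology}

The three theorems are deduced from one inequality. For $2g+n\geq5$, we single out in \S\ref{sec:lag} a mapping class group orbit of \emph{distinguished} curves. Compressing $\Sigma_{g,n}$ along such a curve $\alpha$ gives a marked surface $R$ with a closed moduli space $M(R)$. The characters which are trivial on $\alpha$ form a compact Lagrangian correspondence $\Lambda_\alpha\subset M_{g,n}\times M(R)$.

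\begin{theorem}\label{thm:ineq}
Let $n\geq1$ and $2g+n\geq5$, and let $\alpha,\beta$ be distinguished curves. Suppose $\psi\in\Symp(M_{g,n})$ is symplectically isotopic to the identity and $(\psi\times\mathrm{id})(\Lambda_\alpha)$ is transverse to $\Lambda_\beta$. Then
\[
\#\big((\psi\times\mathrm{id})(\Lambda_\alpha)\cap\Lambda_\beta\big)\geq 2^{-n-2}\, i(\alpha,\beta).
\]
\end{theorem}

To relate the left side to instanton homology we use the central idea of \cite{DS}, which is to approximate Hamiltonian diffeomorphisms by holonomy perturbations. The new ingredient concerns the sutured instanton homology $\SHI$ of Kronheimer and Mrowka \cite{KMsut}. Let $F$ now be any compact connected oriented surface with boundary. Let $\alpha,\beta\subset F$ be simple closed curves such that every component of $F\smallsetminus\alpha$ and of $F\smallsetminus\beta$ meets $\partial F$. Attach $2$-handles to $F\times[-1,1]$ along $\alpha\times\{-1\}$ and $\beta\times\{1\}$. With suture $\partial F\times\{0\}$, the result is a balanced sutured manifold $N(F,\alpha,\beta)$.

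\begin{theorem}\label{thm:shi}
For all such $F,\alpha,\beta$ we have $\dim_\C\SHI(N(F,\alpha,\beta))\geq i(\alpha,\beta)$.
\end{theorem}

\noindent The proof first treats arcs in place of curves. For a fixed arc $b$, the groups obtained by pairing $b$ with the edges of a triangulation are linked by the bypass triangles of Baldwin and Sivek \cite{BS}. We show that the resulting quiver representation is the string module of $b$. The encoding of curves by such modules is familiar from \cite{ABCP,HKK,HRW}. Here it is carried out on homology, so that no bordered instanton theory is required.

\subsubsection*{Relation to the Kronheimer--Mrowka conjecture}

Theorem \ref{thm:shi} is predicted by the conjecture that $\SHI$ agrees with sutured Heegaard Floer homology \cite{KMsut}. Upper bounds for $\SHI$ in terms of Heegaard diagrams were found by Li--Ye \cite{LY} and Baldwin--Li--Ye \cite{BLY}, also by means of bypasses. In particular, $\dim \mathit{KHI}(K)\leq\mathrm{rank}\,\widehat{\mathit{HFK}}(K)$ for $(1,1)$-knots \cite{LY}. The sutured exterior of such a knot is $N(F,\alpha,\beta)$ with $F$ a twice-punctured torus, and $\widehat{\mathit{HFK}}(K)$ is computed by a complex with $i(\alpha,\beta)$ generators. Hence:

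\begin{corollary}
Every $(1,1)$-knot $K$ in $S^3$ or a lens space has $\dim_\C \mathit{KHI}(K)=\mathrm{rank}\,\widehat{\mathit{HFK}}(K)$.
\end{corollary}

\subsubsection*{Outline}

The linear algebra of arcs in a triangulated surface is developed in \S\ref{sec:strings}, and is applied in \S\ref{sec:shi} to prove Theorem \ref{thm:shi}. In \S\ref{sec:lag} we define the Lagrangians $\Lambda_\alpha$ and prove Theorem \ref{thm:ineq}. Theorems \ref{thm:entropy} and \ref{thm:faithful} and Corollary \ref{cor:zero} are proved in \S\ref{sec:entropy}. Finally, Theorem \ref{thm:delpezzo} is proved in \S\ref{sec:delpezzo}.

\section{Arcs and representations of a triangulated surface}\label{sec:strings}

In this section and the next, $F$ is any compact connected oriented surface with non-empty boundary. A \emph{triangulation} $\cT$ of $F$ has all its vertices on $\partial F$. Edges may be loops, and the intervals of $\partial F$ between consecutive vertices count as edges. The sides of a triangle are three distinct edges. We label them $e_0,e_1,e_2$ in the order of the boundary orientation, with indices in $\Z/3$.

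A \emph{representation} $A$ of $\cT$ assigns a finite-dimensional complex vector space $A_e$ to each edge. To each triangle $t$ it assigns maps $A_{e_j}\to A_{e_{j+1}}$ forming a $\Z/3$-graded complex $A|_t$. It is \emph{exact} if every $A|_t$ is acyclic. A morphism is a family of linear maps $A_e\to B_e$ which is a chain map over each triangle.

A \emph{$\cT$-arc} is a properly embedded arc $b$ with endpoints in the interiors of two different boundary edges. It determines a reduced path between two leaves of the graph dual to $\cT$. After an isotopy through $\cT$-arcs, $b$ follows this path. The edges then cut $b$ into \emph{segments}, each joining two different sides of a triangle. Disjoint $\cT$-arcs can be put in this position simultaneously.

Define $S(b)$ by letting $S(b)_e$ have basis $b\cap e$. A segment from $x\in e_j$ to $x'\in e_{j+1}$ in a triangle $t$ contributes the summand $x\mapsto x'\mapsto0$ to $S(b)|_t$. Thus $S(b)$ is exact, and it depends only on the reduced path of $b$.

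For representations $A$ and $B$, consider the map
\[
D:\bigoplus_t\Hom(A|_t,B|_t)\longrightarrow\bigoplus_{e\text{ interior}}\Hom(A_e,B_e).
\]
The domain consists of degree $0$ chain maps, and $D$ takes the difference of the restrictions to $e$ from its two adjacent triangles, ordered in some fixed way. The kernel of $D$ is the space of morphisms $A\to B$. The description of this kernel below is a case of Crawley-Boevey's description of maps between string modules \cite{CB}.

\begin{lemma}\label{lem:strips}
Let $b_0,b_1$ be disjoint $\cT$-arcs such that exactly one boundary edge meets both. Starting from this edge, let $x_1,x_2,\ldots$ and $y_1,y_2,\ldots$ be the successive basis elements of $A=S(b_0)$ and $B=S(b_1)$. Suppose the two reduced paths agree for exactly $k$ steps. Then $D$ is surjective, and any non-zero morphism $A\to B$ is a multiple of the map
\begin{equation}\label{eq:delta}
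x_j\mapsto y_j\quad(j\leq k),\qquad x_j\mapsto0\quad(j>k).
\end{equation}
\end{lemma}

\begin{proof}
A \emph{pair} is a point $x\in b_0$ and a point $y\in b_1$ on the same edge $e$. The pairs on $e$ give a basis of $\Hom(A_e,B_e)$. Let $t$ be a triangle with side $e=e_0$, and consider the segments in $t$ starting at $x$ and $y$.

If these segments are parallel, they end at another pair $(x',y')$, which we call \emph{linked} to $(x,y)$. The chain maps between the two summands are then the multiples of $x\mapsto y$, $x'\mapsto y'$.

If the segments diverge, the only candidate for a chain map is $x\mapsto y$. It is a chain map exactly when the segment at $x$ runs to $e_1$ and the segment at $y$ runs to $e_2$. Since the segments are disjoint, this happens exactly when $x$ is to the right of $y$ as one enters $t$.

Any two segments in a triangle meet a common side, so these maps form a basis for the domain of $D$. Linking arranges the pairs into chains, none of which is cyclic because $b_0$ is an arc. The map $D$ is a direct sum over the chains.

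Consider a chain of $m$ pairs, all on interior edges. The arcs diverge at both of its ends. As one travels along the chain, $b_0$ stays on the same side of $b_1$. The two end triangles are entered in opposite directions of travel, so exactly one of them supplies a chain map. Number the pairs $p_1,\ldots,p_m$ from that end. Up to signs, $D$ sends the basis of its domain to $p_1,\ p_1\pm p_2,\ \ldots,\ p_{m-1}\pm p_m$. It is therefore an isomorphism on this summand.

There is only one pair on a boundary edge, so the only other chain is $p_j=(x_j,y_j)$ for $1\leq j\leq k$. Here the target has basis $p_2,\ldots,p_k$, and the links are sent to $p_2,\ p_2\pm p_3,\ \ldots,\ p_{k-1}\pm p_k$. Thus $D$ is surjective on this summand as well. Its kernel is spanned by \eqref{eq:delta} if the diverging end supplies a chain map, and is zero otherwise.
\end{proof}

A \emph{hexagon} in $F$ is an embedded disk whose boundary consists alternately of three properly embedded arcs, its \emph{long sides}, and three intervals in $\partial F$, its \emph{short sides}.

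\begin{prop}\label{prop:cone}
Let $b_0,b_1,b_2$ be the long sides of a hexagon whose short sides lie in the interiors of three different boundary edges. Let $\delta:S(b_0)\to S(b_1)$ be a non-zero morphism, with kernel $K$ and cokernel $C$. If
\[
0\to C\to E\to K\to0
\]
is a short exact sequence and the representation $E$ is exact, then $E\cong S(b_2)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:strips} we may assume that $\delta$ is the map \eqref{eq:delta}. Then $K$ and $C$ have bases $\{x_j\}_{j>k}$ and $\{y_j\}_{j>k}$. Let $t_0$ be the triangle in which the two paths separate, with $x_k,y_k\in e_0$. Since $\delta$ is a chain map, $x_{k+1}\in e_1$ and $y_{k+1}\in e_2$. The complexes $K|_t$ and $C|_t$ are acyclic for $t\neq t_0$. For $t=t_0$ their homologies are spanned by $x_{k+1}$ and $y_{k+1}$.

The reduced path of $b_2$ follows $b_0$ backwards as far as $x_{k+1}$, crosses $t_0$, and follows $b_1$ from $y_{k+1}$ on. Hence $E'=S(b_2)$ is obtained from $C\oplus K$ by adding the arrow $x_{k+1}\mapsto y_{k+1}$. In particular $E'$ is also an extension of $K$ by $C$.

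An extension of complexes over a field is classified by its connecting homomorphism. For both $E|_t$ and $E'|_t$ this is zero when $t\neq t_0$. For $t=t_0$ it is an isomorphism of lines, because $E$ and $E'$ are exact. After multiplying the map $E\to K$ by a scalar, the connecting homomorphisms therefore agree for every $t$. We obtain isomorphisms $u_t:E|_t\to E'|_t$ which induce the identity on $C|_t$ and $K|_t$.

It remains to make the $u_t$ agree on edges. If $e$ is adjacent to $t$ and $t'$, then $u_t-u_{t'}$ on $E_e$ factors through a map $K_e\to C_e$. Extend and lift this to a map $v_e:S(b_0)_e\to S(b_1)_e$. Since $D$ is surjective, there are chain maps $w_t:S(b_0)|_t\to S(b_1)|_t$ with $w_t-w_{t'}=v_e$ on each interior edge. Subtract from $u_t$ the composite
\[
E|_t\to K|_t\hookrightarrow S(b_0)|_t\xrightarrow{\,w_t\,}S(b_1)|_t\to C|_t\hookrightarrow E'|_t .
\]
The new maps agree on edges. They define a morphism $E\to E'$ inducing the identity on $C$ and $K$, which is therefore an isomorphism.
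\end{proof}

\section{Sutured instanton homology and intersection numbers}\label{sec:shi}

In this section we prove Theorem \ref{thm:shi}. The necessary background is collected in \S\ref{subsec:background}. Arcs are treated in \S\ref{subsec:arcs}, and closed curves in \S\ref{subsec:curves}.

\subsection{Properties of sutured instanton homology}\label{subsec:background}

We recall the definition from \cite[\S7]{KMsut}. Given a balanced sutured manifold $(N,\gamma)$, glue a product $T\times[-1,1]$ along the sutures, where $T$ is a connected surface which we take to have genus at least $2$. The result has two boundary components $\bar R_\pm$. Identify these by any orientation-preserving diffeomorphism which matches the two copies of a basepoint of $T$. This gives a \emph{closure} $Z$, containing a surface $\bar R$ and a circle $\omega$ through the basepoint. Then $\SHI(N,\gamma)=I(Z|\bar R)_\omega$ is the generalized $(2g(\bar R)-2,\,2)$-eigenspace of $(\mu(\bar R),\mu(\mathrm{pt}))$ on $I(Z;\C)_\omega$. We use the following properties.

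\begin{enumerate}
\item[(S1)] The dimension of $\SHI$ is $1$ for products. It is unchanged by attaching product $1$-handles and by reversing orientations, and is multiplicative under disjoint union. It is non-zero for taut sutured manifolds. It is zero if $\bar R$ is homologous to a connected surface of smaller positive genus. See \cite[\S7]{KMsut}.

\item[(S2)] Let $S\subset N$ be a properly embedded oriented surface with no closed components and with $\partial S\subset R(\gamma)$. Suppose each component of $R(\gamma)$ contains at most one circle of $\partial S$, and that this circle is homologically non-trivial there. Then $\SHI$ of the decomposition along $S$ is a summand of $\SHI(N,\gamma)$. This is a case of \cite[Proposition 7.11]{KMsut}.

\item[(S3)] Suppose $\gamma_0,\gamma_1,\gamma_2$ agree outside a disk $\Delta\subset\partial N$, and meet $\Delta$ in the three systems of three parallel chords on six given endpoints. Then the groups $\SHI(-N,-\gamma_j)$ form an exact triangle of bypass maps, whose cyclic direction is determined by the orientation of $\Delta$ \cite[Theorem 1.20]{BS}. The maps are defined up to non-zero scalars. Up to such scalars, maps associated to disjoint disks commute \cite[Lemma 2.34]{LY}.

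\item[(S4)] Let $\kappa\subset Z\smallsetminus(\bar R\cup\omega)$ be a knot with $[\kappa]=0$ in $H_1(Z;\Z/2)$. Then the groups $I(\,\cdot\,|\bar R)_\omega$ of $Z$ and of two consecutive integral surgeries on $\kappa$ form an exact triangle. This is Floer's triangle \cite[Theorem 2.1]{Scaduto}. In general $\omega$ must be replaced by $\omega+\kappa$ on $Z$, which here has no effect.
\end{enumerate}

Let each of $x,y\subset F$ be either a properly embedded arc or a closed curve as in Theorem \ref{thm:shi}, with no common endpoints. Form $\hat F$ by attaching a $1$-handle to $F$ at the ends of each arc, and complete the arcs over these handles. This gives closed curves $\hat x,\hat y\subset\hat F$. Set
\[
d(x,y)=\dim\SHI(N(\hat F,\hat x,\hat y)).
\]

\subsection{The case of arcs}\label{subsec:arcs}

\begin{lemma}\label{lem:base}
If $a,b$ are transverse arcs with $|a\cap b|\leq1$, then $d(a,b)=|a\cap b|$.
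\end{lemma}

\begin{proof}
If the arcs meet once, the Heegaard diagram destabilizes and the sutured manifold is a product. If they are disjoint, then $\hat a\times\{1\}$ lies in $R_+$ and bounds a disk. It is non-separating in $\bar R$, since the cocore of its $1$-handle closes up through $T$ to a dual curve. Compressing $\bar R$ along the disk lowers its genus, and (S1) applies.
\end{proof}

For arcs $a,b$, cancel each $2$-handle of $N(\hat F,\hat a,\hat b)$ against the thickened $1$-handle over which it runs. This leaves $F\times[-1,1]$, whose boundary we view as a bottom and a top copy of $F$ meeting along $\partial F$. The suture becomes the curve $\gamma(a,b)$ obtained from $\partial F$ by band surgery along $a$ in the bottom and along $b$ in the top. Put
\[
V(a,b)=\SHI\big(-(F\times[-1,1]),-\gamma(a,b)\big),\qquad\text{so that}\quad\dim V(a,b)=d(a,b).
\]

Suppose $a_0,a_1,a_2$ are the long sides of a hexagon whose short sides miss $\partial b$. Let $\Delta$ be a disk neighborhood of the bottom copy of the hexagon. The curve $\partial F$ meets $\Delta$ in three boundary-parallel chords. Band surgery along $a_j$ joins two of them and produces three parallel chords. Hence (S3) gives an exact triangle on the groups $V(a_j,b)$. Hexagons in the top copy of $F$ likewise give exact triangles in the second variable. The maps of a top and a bottom hexagon commute up to scalars if their short sides are disjoint.

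Now let $\cT$ be a triangulation and $b$ a $\cT$-arc. Widen each vertex to a short interval of $\partial F$, and push the boundary edges slightly inwards. The edges become disjoint proper arcs and the triangles become hexagons. The spaces
\[
V(b)_e=V(e,b),
\]
with a choice of the bypass maps, therefore form an exact representation $V(b)$. Here we use that the maps circulate in the same direction in every triangle, and we orient $F$ in \S\ref{sec:strings} so that this is the positive direction.

The representation $V(b)$ is defined up to \emph{rescaling}, that is, multiplying each structure map by a non-zero scalar. Rescaling does not change the isomorphism type of $S(b)$, since the basis vectors can be adjusted one at a time along $b$. The same holds for the kernel $K$ in Proposition \ref{prop:cone}.

\begin{prop}\label{prop:arcs}
For arcs $a,b$ with no common endpoints, $d(a,b)\geq i(\hat a,\hat b)$.
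\end{prop}

\begin{proof}
Choose a family $\cB$ of disjoint proper arcs which contains $a$, avoids $\partial b$, and cuts $F$ into disks. After doubling each arc, the two sides of each arc of $\cB$ lie in different disks. We prove the following for all arcs $b$ transverse to $\cB$, by induction on $|b\cap\cB|$:
\begin{itemize}
\item[$(*)$] If $\cT$ has the arcs of $\cB$ among its interior edges and $b$ is a $\cT$-arc, then $V(b)\cong S(b)$.
\end{itemize}
This suffices. Indeed, such triangulations exist, and $\dim S(b)_a$ is the number of points in which $a$ meets an arc isotopic to $b$ in the complement of $\partial a$.

Suppose $|b\cap\cB|\leq1$. Then $b$ lies in one of the disks, or in two different disks joined along one arc. The dual graph of this triangulated polygon is a tree, so the reduced path of $b$ crosses each edge at most once. By Lemma \ref{lem:base}, $V(b)_e$ is a line if $e$ is crossed and is zero otherwise. By exactness, the map between the two lines in each triangle along the path is an isomorphism. Thus $V(b)\cong S(b)$.

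Suppose $|b\cap\cB|\geq2$. Follow an arc of $\cB$ which meets $b$, from one endpoint until it first hits $b$. Push this subarc off $\cB$ to an arc $c$. Choose the side of the push so that both components of $b\smallsetminus c$ meet $\cB$. A thin one-sided collar of $b$ together with a thin neighborhood of $c$ is a hexagon. Its long sides are $b_2=b$ and two arcs $b_0,b_1$, each meeting $\cB$ fewer times than $b$ does.

We may assume that the short sides lie in three different boundary edges. If two lie in the same edge, push that edge into the interior and add a vertex between them. This adds one triangle, and $(*)$ for the larger triangulation restricts to $(*)$ for $\cT$.

Label $b_0,b_1$ so that the bypass maps of the hexagon run
\begin{equation}\label{eq:triangle}
V(b_0)\xrightarrow{\ \delta\ }V(b_1)\longrightarrow V(b_2)\longrightarrow V(b_0).
\end{equation}
They form an exact triangle over each edge, and commute with the structure maps up to scalars. After rescaling the last three terms in turn, all three maps are morphisms. By induction $V(b_0)\cong S(b_0)$ and $V(b_1)\cong S(b_1)$.

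Let $e$ be the boundary edge meeting both $b_0$ and $b_1$. It misses $b_2$, so $V(b_2)_e=0$ by Lemma \ref{lem:base}. Hence $\delta_e$ is an isomorphism of lines, and $\delta\neq0$. By \eqref{eq:triangle}, $V(b_2)$ is an extension of a rescaling of $\ker\delta$, which is isomorphic to $\ker\delta$, by $\operatorname{coker}\delta$. Since $V(b_2)$ is exact, Proposition \ref{prop:cone} gives $V(b_2)\cong S(b_2)$.
\end{proof}

\subsection{The case of closed curves}\label{subsec:curves}

Write $T_\alpha$ for the Dehn twist along $\alpha$.

\begin{lemma}\label{lem:twist}
Let $a$ be an arc meeting the closed curve $\alpha$ transversely once. For any curve $y$, or arc $y$ avoiding $\partial a$, and any $k\geq0$,
\[
d(T_\alpha^ka,y)\leq d(a,y)+k\,d(\alpha,y).
\]
\end{lemma}

\begin{proof}
Since $T^k_\alpha a$ also meets $\alpha$ once, it is enough to treat $k=1$. Let $\kappa=\alpha\times\{-\frac12\}$ in $N(\hat F,\hat a,\hat y)$. It is the core of a solid torus summand of the lower compression body, with meridian $\hat a$. Surgery on $\kappa$ with the surface framing gives $N(\hat F,\alpha,\hat y)$, whose homology has dimension $d(\alpha,y)$ by (S1). One of the two adjacent framings gives $N(\hat F,T_\alpha\hat a,\hat y)$. By (S4), it remains to find a closure in which $\kappa$ is null-homologous mod $2$.

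Close up the cocore of the $1$-handle of $a$ through $T$. This gives a curve $\nu\subset\hat F\cup T$ which meets $\hat a$ once and misses $\hat y$. Then $[\kappa]=u_++u_-$ mod $2$, where $u_+=[\nu]$ and $u_-=[\alpha]+[\nu]$. The class $u_+$ is carried by $\bar R_+$. The class $u_-$ has even intersection with $\hat a$, so it is carried by $\bar R_-$. After adding a suitable class in $T$ to both, each $u_\pm$ is non-zero in $H_1(\bar R_\pm;\Z/2)$. Now choose the gluing diffeomorphism to send $u_+$ to $u_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shi}]
By the hypothesis on $\alpha$ and $\beta$, there are arcs $a,b$ with no common endpoints such that $|a\cap\alpha|=|b\cap\beta|=1$. For any arc $y$ avoiding $\partial a$, we have
\[
d(a,y)+k\,d(\alpha,y)\ \geq\ i(T_\alpha^k\hat a,\hat y)\ \geq\ k\,i(\alpha,\hat y)-i(\hat a,\hat y).
\]
The first inequality combines Lemma \ref{lem:twist} and Proposition \ref{prop:arcs}, and the second is \cite[Proposition 3.4]{FM}. Letting $k\to\infty$ gives $d(\alpha,y)\geq i(\alpha,\hat y)$.

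Apply this to $y=T_\beta^kb$, and use Lemma \ref{lem:twist} with top and bottom exchanged. We obtain
\[
d(\alpha,b)+k\,d(\alpha,\beta)\ \geq\ i(\alpha,T^k_\beta\hat b)\ \geq\ k\,i(\alpha,\beta)-i(\alpha,\hat b).
\]
The number $i(\alpha,\beta)$ is the same in $F$ and in $\hat F$. Letting $k\to\infty$ again proves the theorem.
\end{proof}

\section{Lagrangians from curves and singular instanton homology}\label{sec:lag}

In this section we prove Theorem \ref{thm:ineq}, by bounding a singular instanton homology group from above and from below. Assume $2g+n\geq5$, and let $F\subset\Sigma=\Sigma_{g,n}$ be as in the introduction. A simple closed curve $\alpha\subset F$ is \emph{distinguished} if it is of the type listed here:
\begin{center}
\begin{tabular}{lll}
 & the curve $\alpha$ & the surface $R$\\ \hline
$n$ odd, $g\geq1$ & is non-separating & $\Sigma_{g-1,n}$\\
$n$ odd, $g=0$ & encloses two marked points & $\Sigma_{0,n-2}$\\
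$n$ even, $g\geq1$ & cuts off a torus with one marked point & $\Sigma_{1,1}\sqcup\Sigma_{g-1,n-1}$\\
$n$ even, $g=0$ & encloses three marked points & $\Sigma_{0,3}\sqcup\Sigma_{0,n-3}$
\end{tabular}
\end{center}

Form $C_\alpha$ by attaching a $2$-handle to $\Sigma\times[0,1]$ along $\alpha$. It contains a tangle swept out by the marked points. In the second case, cap off the sphere with two marked points by a ball containing an unknotted arc. Then $\partial C_\alpha$ consists of $\Sigma$ and a copy of $R$. We regard an orientation-preserving identification of this copy with $R$ as part of the data of $\alpha$.

Each component of $R$ has an odd number of marked points. The product $M(R)$ of their moduli spaces is non-empty, closed and simply connected. Let $X_\alpha$ be the set of traceless characters of $\Sigma$ which are trivial on $\alpha$. These are the characters of $C_\alpha$, and they are irreducible because their restrictions to $R$ are.

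The orbifold fundamental group of $C_\alpha$ is the free product of those of the components of $R$, with an extra factor $\Z$ in the first case and $\Z/2$ in the second. Hence $X_\alpha$ is smooth, with tangent space $H^1(C_\alpha;\mathrm{ad})$, and restriction
\[
p_\alpha:X_\alpha\to M(R)
\]
is a fiber bundle. The fiber is $SU(2)$ in the first case, $S^2$ in the second, and $SO(3)$ in the last two. In particular $X_\alpha$ is compact and $H^1(X_\alpha;\R)=0$. Since the inclusion of $\Sigma$ in $C_\alpha$ is surjective on fundamental groups, $X_\alpha$ is a submanifold of $M_{g,n}$.

Define $\Lambda_\alpha\subset M_{g,n}\times M(R)$ to be the graph of $p_\alpha$. It has half the dimension of the product. If $\phi_*$ denotes the action of a mapping class on $M_{g,n}$, then
\begin{equation}\label{eq:equiv}
(\phi_*\times\mathrm{id})(\Lambda_\alpha)=\Lambda_{\phi(\alpha)}.
\end{equation}

Given distinguished curves $\alpha,\beta$, glue $C_\alpha$ to $-C_\beta$ along $\Sigma\sqcup R$. This gives a closed $3$-manifold with a link, $(Y,L)$. A component of $R$ meets $L$ in an odd number of points, so the singular instanton homology $I(Y,L)$ of \cite{KMunknot} is defined. Write $\F=\Z/2$.

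\subsection{An upper bound from holonomy perturbations}

The following is a variant of \cite[Theorem 5.2]{DS}, and the proof follows theirs. We give it because $n$ may be even here, and because we check non-degeneracy without any further perturbation.

\begin{prop}\label{prop:upper}
With $\psi$ as in Theorem \ref{thm:ineq},
\[
\dim_\F I(Y,L;\F)\leq4\,\#\big((\psi\times\mathrm{id})(\Lambda_\alpha)\cap\Lambda_\beta\big).
\]
\end{prop}

\begin{proof}
The right side depends only on $\psi|_{X_\alpha}$, and is unchanged by $C^1$-small changes of this map. Let $\psi_t$ be a symplectic isotopy from the identity to $\psi$. Since $H^1(X_\alpha;\R)=0$, its generating closed $1$-form is exact near $\psi_t(X_\alpha)$. Cutting off the primitives, we may assume that $\psi$ is a compactly supported Hamiltonian diffeomorphism.

A \emph{trace monomial} is a real multiple of the product of the trace functions of a family of disjoint simple closed curves. Finitely many trace functions embed the irreducible characters of a free group in Euclidean space. By the skein relation, every polynomial in trace functions is a sum of trace monomials. Neither fact involves the parity of $n$; see the proof of \cite[Proposition 3.1]{DS}. Thus sums of trace monomials approximate any smooth function on $M_{g,n}$ in $C^2$ on compact sets.

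By \cite[Proposition 3.3]{DS}, the Hamiltonian vector field of a trace monomial is represented at a flat connection $A$ by a $1$-form $W(A)$ supported in annuli around the curves. This form depends only on the restriction of $A$ to the parallel circles in the annuli, and it vanishes along those circles. The flow is therefore $A\mapsto A+tW(A)$. This computation is local to the annuli and is valid for all $n$. The flow is defined for all $t\in\R$ and preserves reducibility, so it restricts to a complete flow on $M_{g,n}$.

Approximate $\psi$ by a composition of autonomous flows, and approximate their Hamiltonians by sums of trace monomials. Then apply the Lie--Trotter product formula. It converges in $C^1$ on compact sets, as one sees by lifting the vector fields to the tangent bundle. We may thus assume that $\psi$ is a composition of time-one flows of trace monomials.

For each factor, insert a layer $[0,1]\times\Sigma$ between $C_\alpha$ and $C_\beta$, carrying the holonomy perturbation given by that monomial as in the proof of \cite[Proposition 4.3]{DS}. In temporal gauge, the perturbed flatness equation on a layer forces the connection along the parallel circles to be independent of $s\in[0,1]$. The equation then reads
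\begin{equation}\label{eq:layer}
F_{A_s}=0,\qquad\partial_sA_s=u'(s)\,W(A_0),
\end{equation}
where $u$ is a cutoff function increasing from $0$ to $1$. Its solutions are $A_s=A_0+u(s)W(A_0)$ with $A_0$ flat.

A critical point of the perturbed Chern--Simons functional on $(Y,L)$ thus determines a point $x\in X_\alpha$ with $\psi(x)\in X_\beta$ and $p_\beta(\psi(x))=p_\alpha(x)$. This is a point of $(\psi\times\mathrm{id})(\Lambda_\alpha)\cap\Lambda_\beta$. The connection is irreducible on each slice $\Sigma$ and on each component of $R$. It is therefore recovered from $x$ up to one gluing sign for each component of $R$. So there are at most four critical points for each intersection point.

We claim that these critical points are non-degenerate. Let $v$ solve the linearized equation at one of them. Its restrictions to $C_\alpha$ and $C_\beta$ define tangent vectors $v_\alpha$ to $X_\alpha$ and $v_\beta$ to $X_\beta$, with the same image in $TM(R)$. On each layer, put $v$ in temporal gauge. It then solves the linearization of \eqref{eq:layer}, and so is the derivative of $A_0+u(s)W(A_0)$ in the direction of its initial value. Hence $d\psi(v_\alpha)=v_\beta$. Transversality gives $v_\alpha=v_\beta=0$.

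It follows that $v$ is an infinitesimal gauge transformation on $C_\alpha$, on $C_\beta$, and on each layer. These transformations agree on collars of the common boundaries, by irreducibility. So $v$ is an infinitesimal gauge transformation on $Y$, which proves the claim.

Finally, the trajectory spaces can be made regular without changing the critical points \cite[Proposition 3.18]{KMyaft}. The critical points then generate a complex computing $I(Y,L;\F)$.
\end{proof}

\subsection{A lower bound from sutured decompositions}

\begin{prop}\label{prop:lower}
We have $i(\alpha,\beta)\leq2^n\dim_\F I(Y,L;\F)$.
\end{prop}

\begin{proof}
Let $N$ be the exterior of $L$. Let $\gamma$ consist of one meridian at each point of $L\cap(\Sigma\cup R)$, with $R_-(\gamma)\subset C_\alpha$ and $R_+(\gamma)\subset C_\beta$. There are $2m\leq2n$ sutures, with a positive even number on each of the $|L|$ boundary tori.

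Removing two adjacent sutures from a torus which has at least four halves the dimension of $\SHI$ \cite[proof of Theorem 3.1]{KMalex}. With two sutures on each torus, $\SHI$ is the singular instanton homology over $\C$ of $L$ with an earring on each component. Adding an earring at most doubles the dimension over $\F$. For these two facts see \cite[Proposition 5.7]{KMunknot} and \cite[\S3, Proposition 5.1]{Xie}, and the proof of \cite[Lemma 6.4]{DS} for links in a general $3$-manifold. Hence
\begin{equation}\label{eq:earring}
\dim\SHI(N,\gamma)\leq2^{m-|L|}\cdot2^{|L|}\dim_\F I(Y,L;\F)\leq2^n\dim_\F I(Y,L;\F).
\end{equation}

Let $R^\circ=R\cap N$. Let $S$ consist of two parallel copies of $R^\circ$, one pushed into $C_\alpha$ and the other into $C_\beta$. Each annulus of $R(\gamma)$ contains at most one circle of $\partial S$, which is its core. Orient $S$ so that, after decomposing, the side facing $\Sigma$ belongs to $R_-$ for the copy in $C_\alpha$, and to $R_+$ for the copy in $C_\beta$. The decomposition along $S$ is then
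\[
N(F,\alpha,\beta)\ \sqcup\ N',
\]
where $N'$ is $R^\circ\times[0,1]$ with three parallel sutures on each vertical annulus. (When $C_\alpha$ includes a capping ball, the exterior of the arc in that ball is only a collar of an annulus in $R_-$. The same applies to $C_\beta$.)

The sutured manifold $N'$ is taut. It is irreducible, and each of $R_\pm$ is a copy of $R^\circ$ together with incompressible annuli. These surfaces are norm-minimizing, since any surface in the same relative class projects to $R^\circ$ with degree one. By (S1), (S2) and Theorem \ref{thm:shi},
\[
\dim\SHI(N,\gamma)\geq\dim\SHI(N(F,\alpha,\beta))\geq i(\alpha,\beta).
\]
Combining this with \eqref{eq:earring} completes the proof.
\end{proof}

Theorem \ref{thm:ineq} follows from Propositions \ref{prop:upper} and \ref{prop:lower}.

\section{Entropy and the symplectic mapping class group of $M_{g,n}$}\label{sec:entropy}

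We now apply Theorem \ref{thm:ineq} to the iterates of a mapping class. Two consequences of Thurston's work \cite{Thurston} are needed. First, if $h(\phi)>0$, there are distinguished curves $\alpha,\beta$ with
\begin{equation}\label{eq:growth}
\limsup_{m\to\infty}\frac1m\log i(\phi^m(\alpha),\beta)\geq h(\phi).
\end{equation}
Indeed, choose finitely many distinguished curves which fill the surface. One of them, $\alpha$, has essential intersection with a pseudo-Anosov component of largest entropy. The hyperbolic length of $\phi^m(\alpha)$ then grows at exponential rate $h(\phi)$. This length is at most a constant times the sum of the intersection numbers with the filling curves, which gives \eqref{eq:growth}.

Second, for $r\geq0$ let $\lambda(r)$ be the larger root of $x^2-(2+r^2)x+1$. This is strictly increasing in $r$, with $\lambda(0)=1$. Thurston's construction, applied in the subsurface filled by two curves $\gamma,\gamma'$, gives
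\begin{equation}\label{eq:thurston}
h(T_\gamma T_{\gamma'}^{-1})=\log\lambda\big(i(\gamma,\gamma')\big);
\end{equation}
see also \cite[\S14.1]{FM}. Note too that every $\xi\in\Gamma_{g,n}$ has a positive power in the subgroup $\Mod(\Sigma_{g,n})$, since that subgroup has finite index.

Intersection bounds were used to estimate volume growth by Frauenfelder and Schlenk \cite{FS}. The averaging argument in the next proof is that of \cite{CGG}.

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Both entropies are homogeneous under positive powers, so we may assume $\xi=\phi$. We may also assume $h(\phi)>0$. Take $\alpha,\beta$ as in \eqref{eq:growth}, and put $P=M_{g,n}\times M(R)$.

Since $M_{g,n}$ is compact, there is a family of Hamiltonian diffeomorphisms $\chi_s$, parametrized by a closed ball $B$, such that $s\mapsto\chi_s(x)$ is a submersion for every $x$. As $p_\beta$ is a submersion, so is
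\[
\Phi:B\times X_\beta\to P,\qquad\Phi(s,x)=(\chi_s(x),p_\beta(x)).
\]

Let $W_m=(f^m\times\mathrm{id})(\Lambda_\alpha)$. By Sard's theorem, $W_m$ is transverse to $(\chi_s\times\mathrm{id})(\Lambda_\beta)$ for almost every $s$. The map $\chi_s^{-1}f^m\phi_*^{-m}$ is symplectically isotopic to the identity. By \eqref{eq:equiv} and Theorem \ref{thm:ineq}, almost every fiber of $\Phi^{-1}(W_m)\to B$ thus has at least $2^{-n-2}i(\phi^m(\alpha),\beta)$ points.

Fix Riemannian metrics, using a product metric on $B\times X_\beta$. Then
\[
2^{-n-2}\,i(\phi^m(\alpha),\beta)\operatorname{vol}(B)\leq\operatorname{vol}\Phi^{-1}(W_m)\leq C\operatorname{vol}(W_m).
\]
The second inequality is the coarea formula, and $C$ depends only on the submersion $\Phi$ of a compact domain. By Yomdin's theorem \cite{Yomdin}, the entropy of a smooth map of a closed manifold is at least the exponential growth rate of the volume of the iterates of any compact submanifold. Therefore $\htop(f)=\htop(f\times\mathrm{id})\geq h(\phi)$.
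\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
One direction is Theorem \ref{thm:entropy}. For the other, we show that the action of $\xi$ itself has entropy at most $(6g+2n-6)h(\phi)$. As before, assume $\xi=\phi$.

The Lipschitz constant of $\phi_*^m$ is at most a constant times the largest word length of the images under $\phi^{-m}$ of fixed generators of $\pi_1(F)$. These lengths grow at exponential rate at most $h(\phi)$ \cite{Bowen}. The claim follows, since a map with Lipschitz constant $\ell\geq1$ on a closed manifold of dimension $d$ has entropy at most $d\log\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
Suppose $2g+n\geq5$, and let $G$ be the image of $\ker\rho_{g,n}$ in $\Mod(\Sigma_{g,n})$. This is a normal subgroup. We first show that $h$ vanishes on $G$. If not, after taking a power we find $\phi\in\Mod(\Sigma_{g,n})\cap\ker\rho_{g,n}$ with $h(\phi)>0$. Take $\alpha,\beta$ as in \eqref{eq:growth}.

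Since $X_\alpha$ is compact and $p_\alpha$ is a submersion, there is a Hamiltonian diffeomorphism $\chi$ with $(\chi\times\mathrm{id})(\Lambda_\alpha)$ transverse to $\Lambda_\beta$. Apply Theorem \ref{thm:ineq} to the curves $\phi^m(\alpha),\beta$ and the map $\chi\phi_*^{-m}$. By \eqref{eq:equiv}, this bounds $i(\phi^m(\alpha),\beta)$ independently of $m$, a contradiction.

For $\phi\in G$ and any curve $c$, the commutator $T_cT_{\phi(c)}^{-1}$ lies in $G$. By \eqref{eq:thurston}, it follows that
\begin{equation}\label{eq:disjoint}
i(c,\phi(c))=0\quad\text{for all $\phi\in G$ and all curves $c$.}
\end{equation}
For $n\geq1$ and $2g+n\geq5$, the mapping class group acts faithfully on isotopy classes of essential non-peripheral curves; see \cite[\S3.4]{FM}. So if $1\neq\phi\in G$, there is such a curve $d$ with $\phi(d)\neq d$. By \eqref{eq:disjoint} these two curves are disjoint, and we can choose $c$ with $i(c,d)>0=i(c,\phi(d))$. The element $T_dT_{\phi(d)}^{-1}$ of $G$ sends $c$ to $T_d(c)$. But $i(c,T_d(c))=i(c,d)^2>0$, contradicting \eqref{eq:disjoint}. Hence $G$ is trivial.

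The remaining cases are $(g,n)=(0,3),(0,4),(1,1),(1,2)$. In each, some non-trivial mapping class fixes every essential non-peripheral unoriented curve. It fixes all trace monomials, and these separate points. It therefore acts as the identity on $M_{g,n}$.
\end{proof}

\section{Intersections of Lagrangian spheres in the del Pezzo surface $\Bl$}\label{sec:delpezzo}

In this section we prove Theorem \ref{thm:delpezzo}. Every essential non-peripheral curve $\gamma\subset\Sigma_{0,5}$ is distinguished. The space $M(R)$ is a point, and $\Lambda_\gamma=\Lambda^+_\gamma$. We write $\simeq$ for Hamiltonian isotopy, which on $M_{0,5}$ is the same as symplectic isotopy.

Let $\sigma_\gamma$ be the half twist in the twice-marked disk bounded by $\gamma$. With a suitable convention for its handedness, $\sigma_\gamma$ acts on $M_{0,5}$ as the symplectic Dehn twist $\tau_{\Lambda_\gamma^+}$, up to isotopy. This is due to Seidel \cite{Seidel}; see \cite[Theorem 3.11]{WW} and \cite[Remark 8.4]{DS}.

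A class $\zeta\in H^1(F;\Z/2)$ multiplies the sign of $\Lambda^\epsilon_\gamma$ by $(-1)^{\zeta(\gamma)}$. It commutes with $T_\gamma=\sigma_\gamma^2$, which acts trivially on $H^1(F;\Z/2)$. Hence
\begin{equation}\label{eq:twists}
\tau_{\Lambda_\gamma^-}\simeq\zeta\,(\sigma_\gamma)_*\,\zeta\quad\text{if }\zeta(\gamma)=1,\qquad\quad\tau^2_{\Lambda_\gamma^\pm}\simeq(T_\gamma)_*.
\end{equation}

\subsection{The lower bound}

The constant in Theorem \ref{thm:ineq} disappears when one compares growth rates, and this yields the sharp inequality. We begin with a standard count.

\begin{lemma}\label{lem:count}
Let $S$ be a Lagrangian sphere in $M_{0,5}$, and let $K,K_1,K_2$ be closed Lagrangians. Suppose the four are pairwise transverse with no triple points. Then $\tau_S^{\pm2}$ has a representative for which $K'=\tau_S^{\pm2}(K)$ is transverse to $S,K_1,K_2$, and
\[
|K'\cap S|=|K\cap S|,\qquad|K'\cap K_j|=|K\cap K_j|+2\,|K\cap S|\,|S\cap K_j|.
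\]
\end{lemma}

\begin{proof}
Choose a Weinstein neighborhood of $S$ which $K,K_1,K_2$ meet in cotangent fibers. Choose a round metric on $S$ for which no two base points of these fibers are antipodal. The map $\tau^{\pm2}_S$ is the normalized geodesic flow for a time whose absolute value decreases from $2\pi$ to $0$ as the covector grows. The image of the fiber at $x$ meets the fiber at $y\neq x$ transversely, once for each geodesic from $x$ to $y$ of length less than $2\pi$. There are two of these. The map preserves $S$, and is the identity outside the neighborhood.
\end{proof}

\begin{prop}\label{prop:dplower}
We have $\mathfrak n(\Lambda_\gamma^\epsilon,\Lambda_{\gamma'}^{\epsilon'})\geq\frac12i(\gamma,\gamma')$.
\end{prop}

\begin{proof}
Assume $i(\gamma,\gamma')>0$. Let $S\simeq\Lambda_\gamma^\epsilon$ and $S'\simeq\Lambda_{\gamma'}^{\epsilon'}$ meet transversely in $q$ points. Put $\phi=T_\gamma T_{\gamma'}^{-1}$, so that $\tau_S^2\tau_{S'}^{-2}\simeq\phi_*$ by \eqref{eq:twists}. Take $\alpha,\beta$ as in \eqref{eq:growth}. Choose $K\simeq\Lambda_\alpha$ and $K_\beta\simeq\Lambda_\beta$ in general position with respect to $S$, $S'$ and each other.

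Apply $\tau_{S'}^{-2}$ and $\tau_S^2$ alternately to $K$, using Lemma \ref{lem:count} and perturbing slightly at each step to remove triple points. Let $x,x',y$ count the intersections of the current sphere with $S,S',K_\beta$. The two steps change $(x,x')$ by
\[
(x,x')\mapsto(x+2qx',\,x'),\qquad(x,x')\mapsto(x,\,x'+2qx).
\]
Each step increases $y$ by at most a fixed multiple of $x+x'$. The composite of the two linear maps has spectral radius $\lambda(2q)$. Hence $y$ grows at exponential rate at most $\log\lambda(2q)$ per pair of steps.

After $m$ pairs of steps the sphere is Hamiltonian isotopic to $\Lambda_{\phi^m(\alpha)}$. By Theorem \ref{thm:ineq}, \eqref{eq:growth} and \eqref{eq:thurston}, the rate is at least $\log\lambda(i(\gamma,\gamma'))$. Therefore $2q\geq i(\gamma,\gamma')$.
\end{proof}

\subsection{The upper bound}

Here an \emph{arc} is an embedded path $c$ in $\Sigma_{0,5}$ joining two distinct marked points and avoiding the others. Taking the boundary $\gamma_c$ of a regular neighborhood identifies isotopy classes of arcs with those of essential non-peripheral curves. We write $\Lambda_c^\epsilon$ and $\sigma_c$ accordingly. The next lemma is the matching sphere construction of \cite{KS}, carried out over an annulus so that both signs occur.

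\begin{lemma}\label{lem:matching}
Let $o,o'$ be two unmarked points, and let $A=S^2\smallsetminus\{o,o'\}$. There are a path $\ell$ from $o$ to $o'$ avoiding the marked points, and a Lagrangian sphere $L_c\subset M_{0,5}$ for each arc $c\subset A$, such that:
\begin{enumerate}
\item[(i)] $L_c\simeq\Lambda_c^{\epsilon(c)}$, where $\epsilon(c)=(-1)^{c\cdot\ell}$;
\item[(ii)] if $c,c'$ are transverse, with $e$ common endpoints and $k$ interior crossings, then $L_c$ and $L_{c'}$ intersect cleanly in $e$ points and $k$ circles.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a core circle of $A$ through the five marked points, made up of arcs $c_1,\ldots,c_5$. Choose $\ell$ to cross this circle once, in $c_5$. Let $L_j=\Lambda_{c_j}^{\epsilon(c_j)}$. Cyclically consecutive spheres $L_j$ meet transversely in one point, and the other pairs are disjoint \cite[\S8]{DS}.

By the Lagrangian neighborhood theorem, a neighborhood of $\bigcup L_j$ is a cyclic plumbing of disk bundles in $T^*S^2$, with the plumbing points at the poles. Rotation about the polar axis lifts to a Hamiltonian circle action on each disk bundle. A plumbing region is a neighborhood of $0\in\C^2$, in which the two spheres are $\R^2$ and $i\R^2$. There both actions agree, up to inversion, with that of $SO(2)\subset U(2)$.

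The zero sets of the moment maps therefore fit together to a set $Q$, which is partitioned into orbits. Near $L_j$ the orbit space is an open subset of $T^*S^1/\pm1$, where $S^1$ is a great circle through the poles. The whole orbit space is oriented by the reduced symplectic form. After shrinking, it is an annulus with five cone points of order $2$.

The Dehn twist $\tau_{L_j}$ commutes with the rotation, and restricts to a Dehn twist of $T^*S^1$. It thus induces a half twist along the image of $L_j$, with the same handedness for all $j$. Identify the orbit space with $A$ so that $L_j$ lies over $c_j$ and these half twists are the $\sigma_{c_j}$. This may require a reflection across the core circle.

We take arcs to be smooth in the orbifold sense at their ends, and define $L_c\subset Q$ to be the preimage of $c$. This is a Lagrangian sphere. Over an interior crossing, two such spheres meet cleanly in an orbit. At a common endpoint their tangent planes are $z\R^2$ and $z'\R^2$ with $z/z'\notin\R$. This proves (ii).

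An isotopy of $c$ gives a Lagrangian isotopy of $L_c$, which is Hamiltonian because $L_c$ is a sphere. Consequently $\tau_{L_j}^{\pm1}(L_c)\simeq L_{c^*}$, where $c^*=\sigma_{c_j}^{\pm1}(c)$. We claim that if (i) holds for $c$, then it holds for $c^*$.

For $j\leq4$, the twist $\tau_{L_j}$ acts as $\sigma_{c_j}$ and does not change signs. Also $\epsilon(c^*)=\epsilon(c)$, since $\sigma_{c_j}$ is supported away from $\ell$. For $j=5$, let $r$ be the number of endpoints shared by $c$ and $c_5$. Then $[c^*]=[c]+r[c_5]$ in the mod $2$ homology of $A$ relative to the marked points, so $\epsilon(c^*)=(-1)^r\epsilon(c)$. On the other hand, by \eqref{eq:twists}, $\tau_{L_5}^{\pm1}$ changes the sign by $(-1)^{\zeta(\gamma_c)+\zeta(\gamma_{c^*})}=(-1)^r$. This proves the claim.

The annular braid group acts transitively on isotopy classes of arcs in $A$. It is generated by the $\sigma_{c_j}$ and a rotation which permutes the $c_j$ cyclically \cite{KP}. Hence every arc is obtained from some $c_j$ by a word in the half twists. Since (i) holds for each $c_j$, it holds for all arcs.
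\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:delpezzo}]
By Proposition \ref{prop:dplower}, only the upper bound remains. If $\gamma$ and $\gamma'$ are isotopic, the signs differ and the spheres are disjoint.

Otherwise write $\gamma=\gamma_c$ and $\gamma'=\gamma_{c'}$. Choose the arcs to be transverse, with $e$ common endpoints and the least possible number $k$ of interior crossings. The boundaries of thin neighborhoods of $c$ and $c'$ cross $4k+2e$ times. They form no unmarked bigon, since such a bigon would give either a way to reduce $k$ or an isotopy from $c$ to $c'$. Thus $i(\gamma,\gamma')=4k+2e$.

Choose $o,o'$ off $c\cup c'$ and apply Lemma \ref{lem:matching}. A small Hamiltonian perturbation replaces each circle of clean intersection by two transverse points \cite[Theorem 3.4.11]{Pozniak}. Hence
\[
\mathfrak n\big(\Lambda_c^{\epsilon(c)},\Lambda_{c'}^{\epsilon(c')}\big)\leq2k+e=\tfrac12i(\gamma,\gamma').
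\]

It remains to realize every pair of signs. If $e\leq1$, then $[\gamma]$ and $[\gamma']$ are independent in $H_1(F;\Z/2)$, and the action of $H^1(F;\Z/2)$ changes the two signs independently.

If $e=2$, that action reverses both signs together. In this case $c\cup c'$ is a mod $2$ cycle, and $\epsilon(c)\epsilon(c')$ is determined by the parity of its intersection with a path from $o$ to $o'$. Both parities occur, since we may place $o$ and $o'$ near a generic point of $c$, either on the same side or on opposite sides. This completes the proof.
\end{proof}

\end{document}
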